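\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\lcm}{\operatorname{lcm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\title{The contact classification of Brieskorn spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two Brieskorn homotopy spheres of dimension at least five are contactomorphic only if they have the same exponents. No condition on the indices of Reeb orbits is imposed.

The proof has two parts. In the first, we use $\ZZ/p$-equivariant Floer theory for large primes to compare the action filtrations that two Brieskorn contact forms induce on the symplectic homology of one Milnor fiber. In the second, we recover the exponents from this comparison by an elementary argument.
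\end{abstract}

\section{Introduction}

For a tuple $a=(a_0,\ldots,a_n)$ of integers $a_j\geq2$, the Brieskorn manifold
\[
\Sigma(a)=\{z\in\CC^{n+1}\mid z_0^{a_0}+\cdots+z_n^{a_n}=0,\ \|z\|=1\}
\]
carries a canonical contact structure. Many of these manifolds are homotopy spheres, and they are the classical source of exotic contact structures on spheres.

Ustilovsky \cite{Us} distinguished infinitely many of the spheres $\Sigma(k,2,\ldots,2)$. Further Brieskorn manifolds were separated by contact homology \cite{vK}, by Rabinowitz Floer homology \cite{Fa}, by equivariant symplectic homology and its mean Euler characteristic \cite{BMvK,Gu,KvK}, and by non-equivariant symplectic homology \cite{APZ,EL,Ue1}. For instance, Uebele \cite{Ue1} treats the manifolds $\Sigma(2\ell,2,2,2)$ and the spheres $\Sigma(78k+1,13,6,3,3)$. Some links without index positivity are distinguished in \cite{GS}. These results concern particular families or finite lists. In this text, we settle the problem for all spheres.

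\begin{thm}\label{main}
Let $n\geq3$ and let $\Sigma(a)$ be a homotopy sphere. Then $\Sigma(b)$ is contactomorphic to $\Sigma(a)$ if and only if $b$ is a permutation of $a$.
\end{thm}

Together with Gray stability, this gives:

\begin{cor}
Sasakian structures on Brieskorn spheres of dimension at least five with different exponents cannot be joined by a path of Sasakian structures, even after applying a diffeomorphism. This holds in particular for the Sasaki--Einstein structures of Boyer, Galicki and Koll\'ar \cite{BGK}.
\end{cor}

The Betti numbers of equivariant symplectic homology are coarse invariants, and the finer ones belong to a filling. They are known to be independent of the filling when all Reeb orbits have index greater than $3-n$. This condition fails already for the Sasaki--Einstein sphere $\Sigma(2,3,7,41)$. The hardest case of Theorem~\ref{main} is $\sum1/a_j>1$ without this condition.

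We do not prove independence of the filling. Instead, we keep the Milnor fiber of $a$ and filter its symplectic homology by both Reeb flows. Passing to $p$-th iterates for a large prime $p$ magnifies differences in action until the grading can see them. This alone does not make the filtration invariant, as irrational ellipsoids show. The additional input is a family of action levels, which we call \emph{walls}, where the Floer complex of the Milnor fiber splits. They occur at those powers of the monodromy that have no fixed points. The result is Theorem~\ref{compare}: at every action level, at least one of two explicit polynomials is the same for $a$ and $b$.

We use two substantial results from the literature. One is the equivariant pants isomorphism of Seidel \cite{Se2} and Shelukhin--Zhao \cite{SZ}; its use for large primes is familiar from Hamiltonian dynamics \cite{Sh}. The other is mirror symmetry for Brieskorn--Pham Milnor fibers \cite{LU2}, which enters only in Lemma~\ref{block}. The class $\eta$ below is a twisted version of the Seidel elements in \cite{Se1,Ue2}, and identity \eqref{cartan} is a twisted version of the Cartan relations in \cite{Wi,SW}.

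This text is organized as follows. Section~\ref{sec2} collects facts about Brieskorn manifolds and states the comparison theorem. Section~\ref{sec3} studies the symplectic homology of one Milnor fiber, and Section~\ref{sec4} proves the comparison theorem. Section~\ref{sec5}, which uses no Floer theory, deduces Theorem~\ref{main}.

\section{Brieskorn manifolds}\label{sec2}

\subsection{Basic definitions}

Throughout, $n\geq3$ and $\rho=\sum_j1/a_j-1$. For $m\in\ZZ$, put
\[
I(m)=\{j: a_j\mid m\},\qquad \nu(m)=|I(m)|,\qquad
g(m)=\sum_j\Big\lfloor\frac m{a_j}\Big\rfloor-m=\rho m-\sum_j\Big\{\frac m{a_j}\Big\}.
\]
Thus $g(m)-g(m-1)=\nu(m)-1$. We call $m$ a \emph{wall} if $\nu(m)=0$ and a \emph{rise} if $\nu(m)\geq2$.

We use the contact form on $\Sigma=\Sigma(a)$ whose Reeb flow at time $\tau$ is $z\mapsto(e^{2\pi i\tau/a_j}z_j)_j$. All periods are integers. The points of period $m$ form the manifold $\Sigma_m=\Sigma\cap\CC^{I(m)}$, which is non-empty exactly when $m$ is a rise.

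As a filling, we take the Milnor fiber
\[
W=\Big\{z\in\CC^{n+1}\;\Big|\;\sum z_j^{a_j}=\epsilon\beta(\|z\|),\ \|z\|\leq1\Big\},
\]
where the cutoff function $\beta$ equals $1$ near $0$ and $0$ near $1$, see \cite{Fa,Ue1}. It is a Liouville domain with $c_1(W)=0$, and both $W$ and $\Sigma$ are simply connected. The group $G=\prod_j\mu_{a_j}$ acts on $W$ by multiplying the coordinates with roots of unity. Its element $\phi=(e^{2\pi i/a_j})_j$ is the monodromy, and it restricts to the time-one Reeb flow on $\Sigma$. The fixed set of $\phi^m$ is $W_m=W\cap\CC^{I(m)}$, which is empty exactly when $m$ is a wall.

\subsection{Topology of Brieskorn manifolds}

Let $\kappa(m)$ be the number of tuples $(k_j)_{j\in I(m)}$ with $0<k_j<a_j$ and $\sum k_j/a_j\in\ZZ$. So $\kappa(m)=1$ for a wall, and $\kappa(m)=0$ if $\nu(m)=1$. A rise with $\kappa(m)>0$ is called \emph{primitive}.

The \emph{support} of a character of $G$ is the set of factors on which it is non-trivial. The \emph{graph} of $a$ has the exponents as vertices, and two of them are joined if they are not coprime. A connected component is \emph{acyclic} if it is a single vertex, or if it has an odd number of vertices and any two of them have greatest common divisor $2$. The following facts are classical \cite{Br,Mi}.

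\begin{enumerate}[(T1)]
\item If $m$ is not a wall, $H^*(W_m;\ZZ)$ is free. Only the trivial character and characters with support $I(m)$ occur in $H^*(W_m;\CC)$.
\item Let $m$ be a rise. The invariant part of $H_*(\Sigma_m/S^1;\CC)$ has rank one in each of the degrees $0,2,\ldots,2\nu(m)-4$. The rest consists of $\kappa(m)$ characters with support $I(m)$, in degree $\nu(m)-2$. In $H_*(\Sigma_m;\CC)$, each of these characters occurs in degrees $\nu(m)-2$ and $\nu(m)-1$, and there are no other non-trivial ones.
\item We have $\kappa(m)=0$ if and only if the graph of $(a_j)_{j\in I(m)}$ has an acyclic component. The manifold $\Sigma(a)$ is a homotopy sphere if and only if the graph of $a$ has at least two acyclic components.
\end{enumerate}

In particular, a sphere has an odd isolated exponent, and therefore $\rho\neq0$. The number $\kappa$ is multiplicative over components. If any two exponents in $I(m)$ have greatest common divisor at most $2$, then $\kappa(m)=1$ when $I(m)$ consists of an even number of even exponents, and $\kappa(m)=0$ otherwise. If two of them have a common divisor $e\geq3$, then $\kappa(m)\neq1$. Indeed, a unique tuple would have all $k_j/a_j=1/2$ by symmetry, and adding $\pm1/e$ to these two entries would give a second one.

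\subsection{Two counting functions}

Assume $\rho\neq0$. We call $|\rho|m$ the \emph{time} of the integer $m$, and write $g_a(t)=g(\lfloor t/|\rho|\rfloor)$. Put
\begin{equation}\label{deg}
\deg(m)=g(m-1)+g(m)+1=2\rho m-n+1-2\sum_j\saw{m/a_j},
\end{equation}
where $\saw{y}=\{y\}-\frac12$ for $y\notin\ZZ$ and $\saw{y}=0$ for $y\in\ZZ$. Define Laurent polynomials in $x$ by
\[
\Lambda(g)=\frac{x^2-x^{2g+2}}{1-x^2},\qquad
K_a(t)=\sum_{0<m\leq t/|\rho|}\kappa(m)\,x^{\deg(m)},\qquad
P_a(t)=K_a(t)+\Lambda(g_a(t)).
\]
The function $K_a$ jumps at walls and at primitive rises. The function $P_a$ jumps exactly at the rises. By (T2), its jump at $m$ is $x^{2g(m-1)+2}$ times the Poincar\'e polynomial of $\Sigma_m/S^1$.

For a second tuple $b$, we write $\sigma=\sum_j1/b_j-1$.

\begin{thm}\label{compare}
Suppose that $\Sigma(a)$ and $\Sigma(b)$ are contactomorphic and that $\rho\neq0$. Then $\sigma$ has the same sign as $\rho$, and for every irrational $t>0$,
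\[
P_a(t)=P_b(t)\qquad\text{or}\qquad K_a(t)=K_b(t).
\]
\end{thm}

\section{Symplectic homology of the Milnor fiber}\label{sec3}

In this section, $\rho\neq0$. Coefficients are in $\CC$ or in $\FF_p$. The prime $p$ is always congruent to $1$ modulo all exponents, and so large that no $\Sigma_m$ or $\Sigma_m/S^1$ has $p$-torsion in its homology. A superscript $\chi$ denotes the isotypic part for a character $\chi$ of $G$.

\subsection{Morse--Bott formalism}

Let $F_t$ be the positive part of the Floer complex of $W$ for a Hamiltonian of slope $t/|\rho|$. It is generated by the orbits of time at most $t$. Let $C$ be the direct limit, and put $V=H(C)=SH^+(W)$. We regard the $F_t$ as a filtration of $C$, with quotients meaning mapping cones. For an integer $m\geq0$, we write $F[m]$ for $F_t$ with $t$ slightly larger than $|\rho|m$. Every subquotient has a Gysin sequence \cite{BO}
\[
\cdots\longrightarrow H_k\longrightarrow H^{S^1}_k\stackrel{u}{\longrightarrow}H^{S^1}_{k-2}\longrightarrow H_{k-1}\longrightarrow\cdots.
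\]

We lower the Conley--Zehnder grading by $n-1$. The Morse--Bott computation of \cite{vK,KvK} then reads
\begin{equation}\label{local}
H_k(F[m]/F[m-1])\cong H_{k-2g(m-1)-2}(\Sigma_m),
\end{equation}
and likewise for $H^{S^1}$, where the circle rotates the loops. The linearized Reeb flow and the action of $G$ are complex linear. Hence the orientation lines have canonical trivializations, and \eqref{local} is $G$-equivariant. Note that generators of time $t$ have degree $\pm2t+O(1)$, with the sign of $\rho$.

\begin{lem}\label{degen}
Over $\CC$, the map $H^{S^1}(F_t)\to H^{S^1}(C)$ is injective, and $H^{S^1}(F_t)$ has Poincar\'e polynomial $P_a(t)$.
\end{lem}

\begin{proof}
By (T2), a character occurs in the groups $H^{S^1}(F[m]/F[m-1])$ only in degrees having the parity of the size of its support. So all connecting maps vanish.
\end{proof}

\subsection{Walls}

For $j\in\ZZ$ and $l\geq0$, let $CF(j,l)$ be the Floer complex of paths $y$ with $y(1)=\phi^jy(0)$, for a Hamiltonian of slope slightly larger than $l$. Its generators come from the fixed set $W_j$ and from Reeb chords of length $\tau\in\{1,\ldots,l\}$. The chords of length $\tau$ form a copy of $\Sigma_{\tau-j}$.

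We grade $\phi$ by means of the Reeb path that joins it to the identity at infinity. Then $\Sigma_m$ contributes in the degrees \eqref{local}, for every $j$. Since $\phi$ multiplies the holomorphic volume form by a constant, $HF(-m,0)\cong H^*(W_m)$ lies in degrees $2\rho m+O(1)$.

The pair of pants, with a flat $\langle\phi\rangle$-bundle, defines products
\[
CF(j,l)\otimes CF(j',l')\longrightarrow CF(j+j',l+l')
\]
of degree $-1$. As $\phi$ has no fixed points, $HF(1,1)\cong H_*(\Sigma)$. Let $\eta$ be the fundamental class. It is $G$-invariant and has degree $1$, so multiplication by $\eta$ preserves degrees.

\begin{prop}\label{shift}
For $0\leq l\leq l'$, multiplication by $\eta$ induces a quasi-isomorphism
\[
CF(j,l')/CF(j,l)\longrightarrow CF(j+1,l'+1)/CF(j+1,l+1).
\]
\end{prop}

\begin{proof}
The spaces of Floer data are contractible, so products commute with continuation maps up to coherent homotopy. By the five lemma, we may assume $l=l'-1$.

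Choose a $G$-invariant Hamiltonian $\mathcal H$ that is $C^2$-small on $W$, strictly convex in the radial coordinate on a thin collar, and of slope $1+\epsilon$ beyond. Use $\mathcal H$, $l'\mathcal H$ and $(l'+1)\mathcal H$ at the three ends. The longest chords of all three lie on one level set of $\mathcal H$, and their actions add up. The two quotients are the top action levels.

Take the equation $(dv-X_{\mathcal H}\otimes\gamma)^{0,1}=0$, with $\gamma$ a closed one-form. The energy of a solution equals the drop in action. So the map between the quotients is computed by the solutions of energy zero, which satisfy $dv=X_{\mathcal H}\otimes\gamma$. They form a copy of $\Sigma_{l'-j}$. Evaluation at the first input is the inclusion into $\Sigma$, and evaluation at the other two ends is a diffeomorphism.

These solutions are regular. By the second variation of the energy identity, the kernel of the linearized operator consists of the solutions of the linearization of $dv=X_{\mathcal H}\otimes\gamma$. It is therefore the tangent space of the family. By our choice of grading, the Fredholm index is also $\dim\Sigma_{l'-j}$. Hence the map is, up to sign, intersection with $[\Sigma]$.
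\end{proof}

Apply the proposition $m$ times, and let the slope tend to infinity. With $SH(\phi^{-m})=\varinjlim_lHF(-m,l)$, we get a $G$-equivariant Mayer--Vietoris sequence
\begin{equation}\label{MV}
\cdots\longrightarrow H^*(W_m)\longrightarrow H(F[m])\oplus SH(\phi^{-m})\longrightarrow V\longrightarrow\cdots,
\end{equation}
in which $SH(\phi^{-m})\to V$ is multiplication by $\eta^m$. Let $N_m\subset V$ be the image of this map. It is graded and $G$-invariant.

Call $m\geq1$ a \emph{$\chi$-wall} if $\chi$ does not occur in $H^*(W_m)$. Walls are $\chi$-walls for every $\chi$. By (T1), if $\chi\neq1$, so is every $m$ for which $I(m)$ is not the support of $\chi$. In Sections~\ref{sec3} and~\ref{sec4}, we also count $0$ as a wall, with $F[0]=0$ and $N_0=V$.

\begin{cor}\label{walls}
\begin{enumerate}[(i)]
\item If $m$ is a $\chi$-wall, then $H(F[m])^\chi$ injects into $V^\chi$, and $V^\chi=H(F[m])^\chi\oplus N_m^\chi$.
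\item Let $\chi\neq1$. For every $t$, one of the two integers $m$ adjacent to $t/|\rho|$ is a $\chi$-wall with $H(F[m])^\chi=H(F_t)^\chi$.
\item The map $u$ vanishes on $H^{S^1}(C;\CC)^\chi$ for $\chi\neq1$. In particular, it vanishes in odd degrees.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from \eqref{MV}. The sets $I(m)$ of consecutive integers are disjoint, so one of them is not the support of $\chi$. By (T2), $\chi$ does not occur in the homology of that $\Sigma_m$, which gives (ii). Hence the non-equivariant connecting maps vanish on the $\chi$-part. By (T2) and Lemma~\ref{degen}, it follows that
\[
\dim V_k^\chi=\dim H_k^{S^1}(C)^\chi+\dim H_{k-1}^{S^1}(C)^\chi.
\]
The Gysin sequence now gives (iii).
\end{proof}

\begin{rmk}
For $\Sigma(2\ell,2,2,2)$, every odd integer is a wall. Since \eqref{MV} holds over any field, this gives another proof that the Morse--Bott differentials in \cite{Ue1} vanish.
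\end{rmk}

\subsection{Between two walls}

\begin{lem}\label{block}
Let $w<t/|\rho|<w'$, where $w$ and $w'$ are consecutive walls. If there is no rise between $w$ and $t/|\rho|$, then $H(F_t/F[w];\CC)^G=0$. Otherwise, this space is spanned by one class of degree $2g(w)+2$ and one class of degree $2g_a(t)+1$. The first class does not vanish in $H(F[w']/F[w];\CC)$.
\end{lem}

\begin{proof}
Call $H(F[w']/F[w])^G$ a \emph{block} if there is a rise between $w$ and $w'$. By Lemma~\ref{degen}, the corresponding equivariant homology has rank one in each even degree from $2g(w)+2$ to $2g(w'-1)$. It suffices to show that every block has dimension two. Then $u$ is injective except in the lowest degree, the same holds on the submodule belonging to $F_t$, and the Gysin sequence gives the claim. A block is non-zero and has Euler characteristic zero, so we must show that it has at most one odd class.

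Put $\Pi=x_0\cdots x_n$ and $\mathbf w=\sum x_j^{a_j}+y\Pi$. Let $\Gamma$ be the group of diagonal matrices that multiply $\mathbf w$ by a scalar $\lambda$. By \cite[Theorem~4.1]{LU2}, the $\ZZ$-graded wrapped Fukaya category of $W$ is equivalent to the category of $\Gamma$-equivariant matrix factorizations of $\mathbf w$; see also \cite{Gam}. Its Hochschild cohomology is $SH^*(W)$ by \cite{Gan,CDGG}, and $SH^k(W)=V_{1-k}$ for all but finitely many $k$.

By \cite{BFK}, in the form stated in \cite[Section~5.1]{LU1}, this Hochschild cohomology is a sum over $\gamma\in\ker\lambda\cong G$. To get the summand of $\gamma$, take the Koszul cohomology of $d\mathbf w$ on the fixed space of $\gamma$, tensor with the determinant of the normal space, and keep the weights $\lambda^i$, $i\in\ZZ$. A class of weight $\lambda^i$ has degree $2i+O(1)$. Its parity is that of its Koszul degree plus the codimension. We count the even classes.

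If $\gamma$ moves $y$, its summand is finite-dimensional. If $\gamma\neq1$ fixes $y$, then $\mathbf w$ restricts to a Brieskorn polynomial that does not involve $y$. The classes then come in pairs of opposite parity, namely $y^{m-1}$ and $y^m\partial_y$ times a monomial $\prod x_j^{k_j}$ in the fixed coordinates, with $k_j\leq a_j-2$. The weight condition says that $k_j\equiv m-1\pmod{a_j}$ and that the coordinates moved by $\gamma$ are those in $I(m)$. So each rise $m$ gives $\kappa(m)$ even classes, of degree $-2\rho m+O(1)$.

Let $\gamma=1$. The common zero set of the $\partial\mathbf w/\partial x_j$ is a curve, so they form a regular sequence, and the even Koszul cohomology is the Jacobian ring. In this ring, $\Pi=0$ and $x_j^{a_j}=0$. The relevant weights are thus spanned by the monomials
\[
X_m=y^m\prod_jx_j^{\,m\bmod a_j},\qquad m\geq0,
\]
of degree $-2g(m)$. If $m\geq1$ is a wall, then $\Pi$ divides $X_m$, so $X_m=0$. Now use $a_jx_j^{a_j-1}=-y\Pi/x_j$. It shows that $X_m$ is a non-zero multiple of $X_{m+1}$ if $\nu(m+1)=1$, and that $X_m=0$ if $m+1$ is a rise. Hence the $X_m$ with $w\leq m<w'$ span a space of dimension at most one, and they all vanish if there is no rise in this range.

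By Corollary~\ref{walls}, the odd classes of $V$ consist of $\kappa(m)$ classes for each rise $m$, together with the odd classes of all blocks. Compare the two counts in degrees of absolute value at most $k$, and let $k\to\infty$. We find that only finitely many blocks have more than one odd class. But multiplication by $\eta^d$, where $d=\lcm_ja_j$, identifies each block with the one $d$ steps later, up to an even shift. So no block has more than one.
\end{proof}

\subsection{The $p$-th power map}

We now work over $\FF_p$. For a complex $Y$ with an action of $\ZZ/p$, let $H^{\ZZ/p}(Y)$ and $\widehat H(Y)$ be its Borel and Tate homology. We grade them so that the natural map $\widehat H_j\to H^{\ZZ/p}_j$ preserves degrees. Both are modules over $H^*(B\ZZ/p)=\FF_p[u,\theta]/(\theta^2)$, and $\widehat H$ is a module over $R=\FF_p[u^{\pm1},\theta]/(\theta^2)$. We use three standard facts.
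\begin{itemize}
\item If $j$ lies below the degrees of $H(Y)$, then $H_j^{\ZZ/p}(Y)=0$.
\item If $j$ lies above these degrees, then $\widehat H_j(Y)\cong H_j^{\ZZ/p}(Y)$.
\item If the action is restricted from the circle, then $\theta H^{\ZZ/p}_{j+1}(Y)=H_j^{S^1}(Y)$ naturally. This is the Leray--Hirsch theorem for $B\ZZ/p\to BS^1$.
\end{itemize}

Let $\psi$ be an exact symplectomorphism of a Liouville domain. By \cite[Theorem~1]{SZ}, the map $\xi\mapsto\xi^{\otimes p}$, followed by the equivariant pants product, gives an isomorphism
\[
\mathcal P\colon HF(\psi)\otimes R\longrightarrow\widehat H(CF(\psi^p)).
\]
The same holds for an action window and its $p$-fold multiple. The product is defined by a family of Floer problems over $B\ZZ/p$, so it is $R$-linear. It is compatible with continuation maps and with the action of $G$. In particular, $H(F_t)\otimes R\cong\widehat H(F_{pt})$. For direct limits such as $C$, we define $\widehat H$ as the direct limit.

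Write $V_{[j]}=\bigoplus_{k\equiv j\,(2)}V_k$. For homogeneous $\xi\in V_{[j]}$, exactly one of the classes $\theta u^i\mathcal P(\xi)$ has degree $j$. Its image in Borel homology defines a linear map
\[
\pi_j\colon V_{[j]}\longrightarrow H_j^{S^1}(C),\qquad\text{with}\quad u\pi_j=\pi_{j-2}.
\]
In the same way, we get $\pi_j\colon H(F_t)_{[j]}\to H_j^{S^1}(F_{pt})$, and similarly for quotients. This map is an isomorphism when $j$ lies above the degrees of $H(F_{pt})$.

The kernel $Q_j=\ker\pi_j\subset V_{[j]}$ does not depend on the contact form. It need not be graded, but it is trapped between graded subspaces.

\begin{prop}\label{trap}
Let $\rho>0$. There is a constant $c$, independent of $p$ and $m$, such that
\[
(N_m)_{[j]}\subset Q_j\quad\text{if }j<2p\rho m-c,\qquad\qquad Q_j\subset N_m\quad\text{if }j>2p\rho m+c.
\]
\end{prop}

\begin{proof}
Let $S$ be the pair of pants that defines $CF(m,m)\otimes CF(-m,l)\to CF(0,m+l)$. Take its $p$-fold cyclic cover, branched at the second input and at the output. Pull back the flat bundle and the Hamiltonian term, and perturb in an equivariant family over $S^\infty$, as in \cite{SZ}. This defines an equivariant map
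\[
CF(m,m)^{\otimes p}\otimes CF(-pm,pl)\longrightarrow CF(0,pm+pl).
\]
Insert the invariant cycle $(\eta^m)^{\otimes p}$ and let $l\to\infty$. We obtain an equivariant map $E\colon B\to C$, where $B=\varinjlim_lCF(-pm,pl)$. Its underlying non-equivariant map is multiplication by $\eta^{pm}$.

For homogeneous $\xi\in SH(\phi^{-m})$, we have
\begin{equation}\label{cartan}
E(\mathcal P(\xi))=\pm\mathcal P(\eta^m\xi).
\end{equation}
To see this, consider the $p$-fold cyclic covers of $S$ branched at the output and at one interior point. Insert $\eta^m$ and $\xi$ at all lifts of the two inputs. When the interior point moves to the second input, the cover degenerates to the left-hand side. When it moves to the output, the cover degenerates to the right-hand side. A path between these positions gives an equivariant chain homotopy.

Since $\mathcal P$ is an isomorphism for $\phi^{-m}$ as well, \eqref{cartan} shows that the image of $\widehat H(B)$ in $\widehat H(C)$ is $\mathcal P(N_m\otimes R)$.

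The homology of $B$ lies in degrees at least $2p\rho m-c$. So $H_j^{\ZZ/p}(B)=0$ for smaller $j$, which gives the first inclusion.

By Proposition~\ref{shift}, the cone $A$ of $E$ is quasi-isomorphic to the cone of $CF(-pm,0)\to F[pm]$. Its homology lies in degrees at most $2p\rho m+c$. For larger $j$, we thus have $\widehat H_j(A)\cong H_j^{\ZZ/p}(A)$. A class in $\widehat H_j(C)$ that vanishes in Borel homology then vanishes in $\widehat H_j(A)$, so it comes from $\widehat H_j(B)$. This gives the second inclusion.
\end{proof}

\section{Comparing two Reeb flows}\label{sec4}

\subsection{The second filtration}

Let $\Sigma(a)$ and $\Sigma(b)$ be contactomorphic, with $\rho\neq0$. After composing with complex conjugation, we may assume that the coorientations agree. The contact form of $\Sigma(b)$ then defines a second filtration of the complex $C$ of $W=W_a$. Its graded pieces are given by \eqref{local} for $b$.

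By Lemma~\ref{degen}, $H^{S^1}(C)$ is non-zero in degrees of arbitrarily large absolute value and of the sign of $\rho$. The generators belonging to $b$ have degrees $2\sigma m+O(1)$. Hence $\sigma$ has the same sign as $\rho$. Let $F'_t$ be the part of the second filtration with $|\sigma|m\leq t$. The maps $\pi_j$ are defined for $F'_t$ too, compatibly with $F'_t\to C$. From now on, the standing assumptions on $p$ refer to both tuples.

\begin{lem}\label{degen2}
Over $\CC$, the map $H^{S^1}(F'_t)\to H^{S^1}(C)$ is injective, and $H^{S^1}(F'_t)$ has Poincar\'e polynomial $P_b(t)$.
\end{lem}

\begin{proof}
The series $P_a(\infty)$ and $P_b(\infty)$ have finite coefficients. The spectral sequence of $F'$ and Lemma~\ref{degen} give $P_a(\infty)\leq P_b(\infty)$ coefficientwise. Using the filling $W_b$ instead gives the opposite inequality. So the spectral sequence degenerates.
\end{proof}

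Fix an irrational $t>0$. Let $v_k$ and $e_k$ be the dimensions of $H_k(F_t;\CC)$ and $H_k^{S^1}(F_t;\CC)$. Define $v'_k$ and $e'_k$ in the same way for $F'_t$.

\begin{prop}\label{ineq}
\begin{enumerate}[(i)]
\item For odd $k$, we have $e'_k\geq e_k$.
\item For even $k$, we have $v'_k-v'_{k-1}\leq v_k-v_{k-1}+\delta_{k,2g_a(t)+2}$.
\end{enumerate}
\end{prop}

For the proof, choose $\epsilon>0$ such that $[t,t+2\epsilon]$ has irrational endpoints and contains no multiple of $\rho$ or $\sigma$. The statement for a given $k$ involves finitely many groups and maps, all defined over $\ZZ$. We take $p$ so large that they have the same ranks over $\FF_p$ as over $\CC$.

\subsection{The case $\rho>0$}

\emph{Step 1.} Put $Z'=F'_{p(t+2\epsilon)}/F'_{pt}$, and define $Z$ in the same way for $F$. We claim that, over $\FF_p$, the map $u$ vanishes on $H^{S^1}(Z')$ in odd degrees, and on $H^{S^1}(Z)^\chi$ in all degrees if $\chi\neq1$.

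An orbit in $Z'$ with multiplicity divisible by $p$ would be the $p$-th iterate of an orbit with time in $[t,t+2\epsilon]$. There is no such orbit. So, over the $p$-adic integers, the equivariant homology of each family in $Z'$ is the homology of its orbit space, which is torsion-free. The spectral sequence of $Z'$ degenerates in characteristic zero by Lemma~\ref{degen2}, and hence also over the $p$-adic integers. Thus $H^{S^1}(Z')$ is torsion-free over them. In characteristic zero, it is a subquotient of $H^{S^1}(C)$, where Corollary~\ref{walls}(iii) applies. Reducing modulo $p$ proves the claim for $Z'$. The proof for $Z$ is the same.

\medskip
\emph{Step 2.} Let $j$ be within distance $2$ of $2p(t+\epsilon)$. We claim that
\[
H(F'_t)_{[j]}\longrightarrow V_{[j]}/Q_j
\]
is injective for even $j$ and surjective for odd $j$.

For large $p$, the number $j$ lies far above the degrees of $X=F'_{pt}$ and far below those of $C/F'_{p(t+2\epsilon)}$. So $\pi_j$ identifies $H(F'_t)_{[j]}$ with $H_j^{S^1}(X)$, and $u$ is injective on the latter. Also, $C/X$ and $Z'$ have the same equivariant homology in degrees near $j$.

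If $j$ is even, the connecting map $H_{j+1}^{S^1}(Z')\to H_j^{S^1}(X)$ vanishes, because it commutes with $u$ and $u$ kills its source. So $H_j^{S^1}(X)$ injects into $H_j^{S^1}(C)$. If $j$ is odd and $\xi\in V_{[j]}$, then $\pi_j\xi=u\pi_{j+2}\xi$ vanishes in $H_j^{S^1}(Z')$. So it comes from $X$. This proves the claim.

For $\chi\neq1$, both arguments apply to the $\chi$-part of $F$ in both parities. Hence
\[
V_{[j]}^\chi=H(F_t)^\chi_{[j]}\oplus Q_j^\chi.
\]

\emph{Step 3.} For $\chi\neq1$, let $m_\chi$ be the $\chi$-wall from Corollary~\ref{walls}(ii). The spaces $Q_j^\chi$ and $(N^\chi_{m_\chi})_{[j]}$ are complements of the same subspace. By Proposition~\ref{trap}, one contains the other. So they are equal.

Let $w<t/\rho<w'$ be consecutive walls, and put
\[
N^-=N_w^G\oplus\bigoplus_{\chi\neq1}N^\chi_{m_\chi},\qquad
N^+=N_{w'}^G\oplus\bigoplus_{\chi\neq1}N^\chi_{m_\chi}.
\]
These spaces are graded, and $N^+_{[j]}\subset Q_j\subset N^-_{[j]}$ by Proposition~\ref{trap}. By Step 2, $H_k(F'_t)$ injects into $(V/N^+)_k$ for even $k$, and surjects onto $(V/N^-)_k$ for odd $k$. For even $k$, we get
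\[
v'_k-v'_{k-1}\leq\dim(V/N^+)_k-\dim(V/N^-)_{k-1}.
\]

By Corollary~\ref{walls}(i), $V/N^\pm$ has the same non-invariant part as $H(F_t)$. Its invariant part is $H(F[w'])^G$ for the upper sign and $H(F[w])^G$ for the lower sign. Now apply Lemma~\ref{block}. Suppose there is a rise between $w$ and $t/\rho$. Then $V/N^+$ and $H(F_t)$ have the same even part, and the odd part of $V/N^-$ lacks just one class, of degree $2g_a(t)+1$. Suppose there is no such rise. Then the odd parts agree, and $V/N^+$ has at most one extra even class, of degree $2g(w)+2=2g_a(t)+2$. In both cases, (ii) follows.

For odd $k$, the Gysin map $V_k\to H_k^{S^1}(C)$ is the projection onto the characters whose support has odd size. So the surjection from $H_k(F'_t)$ onto this part of $(V/N^-)_k$ factors through $H_k^{S^1}(F'_t)$. Its target has dimension $e_k$, which proves (i).

\subsection{The case $\rho<0$}

Let $j$ be within distance $2$ of $-2p(t+\epsilon)$. Now $j$ lies below the degrees of $F_{pt}$, so $Q_j$ contains the image of $H(F_t)_{[j]}$. Also, $j$ lies above the degrees of $C/F_{p(t+2\epsilon)}$, so $\pi_j$ is injective on $H(C/F_{t+2\epsilon})_{[j]}$. Hence $Q_j$ is exactly the image of $H(F_t)_{[j]}$. The same argument applies to $F'$. Thus $H(F_t)$ and $H(F'_t)$ have the same image in $V$.

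For odd $k$, the group $H_k^{S^1}(F_t)$ is the image of $H_k(F_t)$ in $H_k^{S^1}(C)$, because $u$ vanishes in odd degrees. The same holds for $F'_t$, so $e'_k=e_k$.

For even $k$, the Gysin sequence contains
\[
0\longrightarrow H_{k-1}^{S^1}(F'_t)\longrightarrow H_k(F'_t)\longrightarrow H_k^{S^1}(F'_t),
\]
and similarly for $C$. By Lemma~\ref{degen2}, $H_k(F'_t)$ therefore injects into $V_k$, so $v'_k\leq v_k$. By Corollary~\ref{walls} and Lemma~\ref{block}, the kernel of $H(F_t)\to V$ is at most one-dimensional and lies in degree $2g_a(t)+1$. So $v'_{k-1}\geq v_{k-1}-\delta_{k,2g_a(t)+2}$. This completes the proof of Proposition~\ref{ineq}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{compare}]
Since $u$ vanishes in odd degrees, the Gysin sequence gives $v_k-v_{k-1}=e_k-e_{k-2}$ for even $k$, and the same for $F'_t$. Apply Proposition~\ref{ineq} to both fillings $W_a$ and $W_b$. By (i), the polynomial $D=(1-x^2)(P_b(t)-P_a(t))$ has no terms of odd degree. By (ii),
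\[
-x^{2g_b(t)+2}\leq D\leq x^{2g_a(t)+2}
\]
coefficientwise. As $D(1)=0$, either $D=0$ or $D=x^{2g_a(t)+2}-x^{2g_b(t)+2}$. The first case says $P_a(t)=P_b(t)$, and the second says $K_a(t)=K_b(t)$.
\end{proof}

\section{Recovering the exponents}\label{sec5}

Let $\Sigma(a)$ and $\Sigma(b)$ be homotopy spheres of the same dimension that satisfy the conclusion of Theorem~\ref{compare}. We show that $a=b$ up to order, which proves Theorem~\ref{main}.

Write $\sigma/\rho=r/s$ in lowest terms, and assume $r\geq s$. The integer $m$ of $a$ has the same time as the integer $ms/r$ of $b$, if this is an integer. We then call the two \emph{partners}. At a time where a tuple has no integer, we give it the values $\nu=1$ and $\kappa=0$.

\subsection{Transitions}

Put $h=g_a-g_b$. With $m=\lfloor t/|\rho|\rfloor$ and $m'=\lfloor t/|\sigma|\rfloor$, we have
\begin{equation}\label{h}
h(t)=\rho m-\sigma m'+\sum_j\{m'/b_j\}-\sum_j\{m/a_j\}.
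\end{equation}
We say that \emph{state K} holds at $t$ if $K_a(t)=K_b(t)$, and that \emph{state P} holds if $P_a(t)=P_b(t)$. At least one of them holds, and both hold exactly when $h(t)=0$. The function $h$ is periodic and vanishes near $t=0$, so $K_a(\infty)=K_b(\infty)$.

\begin{lem}\label{trans}
At every time, one of the following occurs.
\begin{enumerate}
\item[(K)] State K holds before and after. Then $\kappa_a=\kappa_b$, and the degrees agree if this number is non-zero.
\item[(P)] State P holds before and after, and $\nu_a,\nu_b\leq1$.
\item[(X)] One tuple has a wall, and the other has a rise with $\kappa=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that P holds on both sides and that one tuple has a rise. Then $P_a$ and $P_b$ jump by the same polynomial. Its lowest and highest degrees determine $g$ before and after. So $h=0$ on both sides, and we are in case (K).

It remains to treat the case that only K holds on one side and only P on the other. On the latter side, $K_a-K_b=\Lambda(g_b)-\Lambda(g_a)\neq0$, and the non-zero coefficients of this polynomial are all $1$ or all $-1$. So the jump $\kappa_ax^{\deg_a}-\kappa_bx^{\deg_b}$ is a single monomial, say with coefficient $+1$. Let $m$ be the integer of $a$. The monomial is $x^{2g(m)+2}$ if P holds afterwards, and $x^{2g(m-1)}$ if P holds before. In both cases, \eqref{deg} gives $\nu_a=0$. So $\kappa_a=1$ and $\kappa_b=0$. Finally, $\nu_b=1$ would give $h=0$ on the other side.
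\end{proof}

In particular, a primitive integer of either tuple has a partner with the same $\kappa$ and the same degree. By \eqref{deg}, these partners $m,m'$ satisfy
\begin{equation}\label{sawid}
\sum_j\saw{m/a_j}=\sum_j\saw{m'/b_j}.
\end{equation}

\begin{lem}\label{twos}
If one tuple contains the exponent $2$ at least twice, the other contains it at least once. If both contain it a positive even number of times, then $\rho=\sigma$.
\end{lem}

\begin{proof}
With two exponents $2$, we have $g(m)\geq-1$ for all $m\geq0$, so $x^{-2}$ does not occur in $K(\infty)$. With none, $2$ is a wall of degree $-2$. This proves the first claim. In the second case, $1$ and $2$ are the first integers with $\kappa>0$ for both tuples, and $2$ is primitive. State K holds before and after the integer $2$ of $a$, so its partner is $2$.
\end{proof}

\subsection{Tuples without primitive integers}

Suppose that neither tuple has a primitive integer. If two exponents had a common divisor $\geq3$, the least common multiple of their component would be primitive. So would be the least common multiple of a positive even number of even exponents that includes all exponents $2$. Hence the exponents are pairwise coprime, except that $2$ may occur an odd number of times.

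\medskip
\emph{First case: one tuple, say $a$, contains $2$ exactly $q\geq3$ times.} For consecutive walls $w<w'$, we have
\[
\tfrac12(\deg w'-\deg w)=-1+\sum_{w<m<w'}(\nu(m)-1).
\]
The minimum of this expression is $q-2$ if $3$ is not an exponent, and $q-1$ if it is. Indeed, there is an even integer between $w$ and $w'$. If $3$ is an exponent and $w'=w+2$, this integer is divisible by $3$. The minimum is attained at $w=m-1$, $w'=m+1$, where $6\mid m$ and $m\equiv2$ modulo all exponents $\geq5$. So the degrees of the walls are non-negative and strictly increasing.

By Lemma~\ref{twos}, $b$ contains $2$, say $q'$ times. If $q'=1$, then either $3$ is a wall of degree $-2$, or $3$ is an exponent and two walls have the same degree. Both contradict $K_a(\infty)=K_b(\infty)$. So $q'\geq3$, and the two sequences of degrees coincide. Their minimal gap gives $q=q'$, since $q$ and $q'$ are odd.

Suppose that $z$ is the smallest exponent contained in only one tuple. It is a wall for the other tuple, say the $k$-th one. The $k$-th wall of the first tuple comes after $z+1$, so it has larger degree. This is a contradiction.

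\medskip
\emph{Second case: both tuples are pairwise coprime.} For $J\subset\{0,\ldots,n\}$, put $a_J=\prod_{j\in J}a_j$. Write $S_y(t)=\saw{t/|y|}$, and set
\[
\mathcal D_a=\sum_J(-1)^{|J|}S_{\rho a_J},\qquad
\mathcal U_a=\sum_{|J|\geq2}(-1)^{|J|}S_{\rho a_J}.
\]
At $x=1$, inclusion--exclusion gives $K_a(t)=\sum_J(-1)^{|J|}\lfloor t/(|\rho|a_J)\rfloor$, and $P_a(t)$ is the same sum over $|J|\geq2$. The differences $K_a-K_b$ and $P_a-P_b$ are bounded by $|h|$, so their linear terms cancel. Their constant terms cancel because $n$ is the same. Thus $(\mathcal D_a-\mathcal D_b)(\mathcal U_a-\mathcal U_b)=0$ almost everywhere. If $\langle\cdot,\cdot\rangle$ denotes twelve times the mean value of the product, we get
\begin{equation}\label{L2}
\langle\mathcal D_a,\mathcal U_a-\mathcal U_b\rangle+\langle\mathcal D_b,\mathcal U_b-\mathcal U_a\rangle=0.
\end{equation}

By Franel's formula \cite{Fr}, $\langle S_y,S_{y'}\rangle=\omega(y/y')$, where $\omega(k/l)=1/(kl)$ for coprime $k,l>0$. Factor a positive rational number as $y=y_*\prod y_j$, where $y_j$ involves only the primes of $a_j$, and $y_*$ none of them. Then
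\[
\langle\mathcal D_a,S_{\rho y}\rangle=\omega(y_*)\prod_j\big(\omega(y_j)-\omega(y_j/a_j)\big).
\]
The two numbers in the $j$-th factor are at most $1$, and their ratio lies between $1/a_j$ and $a_j$. So this factor has absolute value at most $1-1/a_j$, with equality only for $y_j\in\{1,a_j\}$. With $\delta=\prod(1-1/a_j)$, we get $|\langle\mathcal D_a,S_{\rho y}\rangle|\leq\delta$. Equality holds only for $y=a_J$, and then the value is $(-1)^{|J|}\delta$.

The sums $\mathcal U_a$ and $\mathcal U_b$ have the same number of terms. So the first summand of \eqref{L2} is non-negative, and likewise the second. Hence both vanish. This means that each $\sigma b_{J'}$ with $|J'|\geq2$ is of the form $\rho a_J$, and vice versa. The largest ones give $\rho\prod a_j=\sigma\prod b_j$. Taking $|J'|=n$ shows that each $b_j$ is a product of some of the $a_i$. As the $n+1$ numbers $b_j$ are pairwise coprime, $a=b$.

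\subsection{Shared exponents}

From now on, at least one tuple has a primitive integer. Call an exponent $z$ \emph{shared} if it is isolated in both graphs and $r\equiv s\pmod z$.

If $z$ is isolated in both graphs and prime to $rs$, then it is shared. To see this, take a primitive integer and its partner. Vary them over the non-zero residues modulo $z$, keeping their residues modulo all other exponents. By \eqref{sawid}, $\saw{m/z}-\saw{m'/z}$ is constant. It is also an odd function of the residue, so it is zero. Hence $r\equiv s\pmod z$.

\begin{lem}\label{shared}
There is an odd shared exponent. If neither tuple contains $2$ twice, every isolated exponent of $a$ is shared.
\end{lem}

\begin{proof}
\emph{First case: two exponents of one tuple have a common divisor $\geq3$.} Then this tuple has an integer with $\kappa\geq2$. By Lemma~\ref{trans}, the set $\mathcal R$ of times with $\kappa\geq2$ is the same for both tuples, so both are of this kind.

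Let $A_1,A_2,\ldots$ be the acyclic components of $a$, and let $T_i$ be the set of primes occurring in $A_i$. The time of $m$ lies in $\mathcal R$ if and only if the remaining components contribute a factor $\geq2$ to $\kappa(m)$ and, for each $i$, an even number of elements of $A_i$ divide $m$. These conditions involve disjoint sets of primes.

Call a finite set of primes \emph{forbidden} if the elements of $\mathcal R$ cannot have arbitrarily large valuations at all of them at once. Each $T_i$ is forbidden. A set that omits a prime $\ell_i\in T_i$ for every $i$ is not forbidden: take $m$ prime to the $\ell_i$ and highly divisible by all other relevant primes. So the $T_i$ are the minimal forbidden sets, and they are the same for $a$ and $b$.

Now consider the vectors of valuations at $T_i$ of the elements of $\mathcal R$. The smallest one is that of $\rho$, and also that of $\sigma$. So $r$ and $s$ are prime to $T_i$. The whole set of vectors then determines the parity of $\#\{c\in A_i:c\mid m\}$ for every $m$. It therefore determines the multiplicities of the elements of $A_i$ modulo $2$. Only the exponent $2$ can be repeated in an acyclic component. So $a$ and $b$ have the same acyclic components up to pairs of exponents $2$, and the lemma follows.

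\medskip
\emph{Second case: within each tuple, all greatest common divisors are at most $2$.} This case is symmetric in $a$ and $b$. Call partners $(m,m')$ \emph{good} if both are even and at least one is primitive. Both then have $\kappa=1$. The numbers $\tilde a_j=a_j/\gcd(a_j,m)$, for $j\notin I_a(m)$, are pairwise coprime and larger than $1$. Define $\tilde b_i$ similarly.

Suppose that $m'$ is primitive. We have $I_a(\tilde a_jm)=I_a(m)\cup\{j\}$, so $\kappa_a(\tilde a_jm)=0$. Hence $\tilde a_jm'$ is not primitive, which means that $\tilde a_j$ is a multiple of some $\tilde b_i$. By coprimality, there are at most as many $\tilde a_j$ as $\tilde b_i$. So $m$ is primitive too. By symmetry,
\begin{equation}\label{transverse}
\{\tilde a_j\}=\{\tilde b_i\}\qquad\text{for every good pair.}
\end{equation}

Suppose that both tuples contain $2$ a positive even number of times. Then $\rho=\sigma$ and $(2,2)$ is good. By \eqref{transverse}, the other exponents of both tuples arise from one list of pairwise coprime numbers $c>1$ by doubling some of them. The equation $\rho=\sigma$ says that $\sum\pm1/c=0$, summed over the numbers that are doubled in only one tuple. So there are none, and $a=b$. We exclude this situation from now on.

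We claim that a good pair exists. It suffices to find a primitive integer whose double is primitive. At most one exponent of a tuple is divisible by $4$, and any primitive integer works unless this exponent divides its double and not the integer itself. We can arrange for that exponent to divide a primitive integer, unless the only other even exponents are an even number $q$ of twos. In that case the integer $2$ works, unless the exponent is $4$.

So if the claim fails, one tuple consists of $q$ twos, a four and a set $Z$ of odd exponents, with $q>0$ even. The other has no primitive integer, so it consists of $q'$ twos and a set $Z'$ of odd exponents, with $q'$ odd. For $z'\in Z'$, the partner of the integer $2z'$ of the first tuple is divisible by $z'$. So $2z'$ is not primitive, and $z'$ is divisible by an element of $Z$. Hence $|Z'|\leq|Z|$, that is, $q'>q$. The primitive integer $2$ has degree $q-2$. Its partner is a wall other than the first, so it has degree at least $2(q'-2)>q-2$. This contradiction proves the claim. In particular, both tuples have primitive integers, and so all isolated exponents are odd.

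Let $z$ be an isolated exponent of $a$. Removing the primes of $z$ from $m$, we get a good pair with $m$ prime to $z$. By \eqref{transverse}, $z=\tilde b_i$ for some $i$.

Suppose that $b_i$ is odd, and hence isolated. Let $y$ be the part of $m'$ made of primes of $b_i$. Then $(m/y,m'/y)$ is good, and its list \eqref{transverse} contains both $z$ and its multiple $b_i$. So $b_i=z$. Since $y$ divides $m$, we get $y=1$. Thus $z$ is prime to $rs$, and it is shared.

Suppose that $b_i$ is even, and that $m'$ is divisible by an exponent $c\neq2$ of $b$. Choose a prime $\ell$ dividing $c/2$; it does not divide $z$. Divide $zm'$ by a power of $\ell$ so that, among the exponents dividing it, only $c$ is lost. The result is primitive, but its partner is divisible by $z$, which is impossible. So only twos divide $m'$, and $b$ contains $2$ a positive even number of times.

Hence every isolated exponent of one tuple is shared, unless the other tuple contains $2$ a positive even number of times. This exception applies to at most one of the tuples, so the lemma follows.
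\end{proof}

\subsection{The time scales agree}

\begin{prop}
We have $r=s$.
\end{prop}

\begin{proof}
Suppose $r>s$. Since there is an odd shared exponent, $r>3$. We first show that one of the following holds:
\begin{enumerate}[(1)]
\item there are two shared exponents;
\item both tuples contain $2$.
\end{enumerate}
Otherwise, by Lemmas~\ref{twos} and~\ref{shared}, $a$ has only one isolated exponent and contains $2$ at most once. So it has an acyclic component with at least three vertices. The least common multiple of two of them is primitive, provided that the pair includes $2$ if this occurs. These integers have greatest common divisor $2$, and they are all divisible by $r$. This contradicts $r>3$.

In case (1), let $Z$ consist of two shared exponents, and let $M$ be their product. In case (2), let $Z$ consist of one odd shared exponent $z$, and put $M=2z$. In both cases, $M\geq6$.

Choose $L$ prime to $Z$ and divisible by $r$ and by the other exponents of $a$, such that $Ls/r$ is divisible by the other exponents of $b$. The fraction $\vartheta=(r-s)/(Mr)$ has a denominator larger than $1$ that divides $L$. For every denominator larger than $1$, there is a reduced fraction in $[\frac16,\frac56]$. So we can choose $v$ prime to $L$ such that $v\vartheta$ has distance at least $\frac16$ from $\ZZ$. Choose $m_1,m_2>1$ with
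\[
m_1\equiv m_2\equiv v\pmod L,\qquad m_1\equiv-1,\quad m_2\equiv1\pmod z\quad\text{for all }z\in Z.
\]
Then $m_1$ and $m_2$ are walls of $a$ without partners, so their transitions are of type (P). The integers $m_1+1$ and $m_2-1$ are rises. If they have partners, these are divisible by the elements of $Z$ and so are not walls. Hence their transitions are of type (K).

Put $y_i=\lfloor m_is/r\rfloor$. Strictly between the times of $m_1$ and $m_1+1$, at most one integer of $b$ occurs, namely $y_1+1$. Let $\epsilon_1=1$ if it occurs there and is a wall, and $\epsilon_1=0$ otherwise. The state is P at the start of this interval and K at its end. If $\epsilon_1=1$, the transition at $y_1+1$ is (P), so $h=0$ after it. If $\epsilon_1=0$, state K holds on the whole interval, so $h=0$ at the start. Thus $h=-\epsilon_1$ just after $m_1$.

Similarly, let $\epsilon_2=1$ if $y_2$ occurs strictly between $m_2-1$ and $m_2$ and is a wall, and $\epsilon_2=0$ otherwise. Then $h=\epsilon_2$ just before $m_2$, and so $h=\epsilon_2-1$ just after it.

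Now compare these two values using \eqref{h}. We have $y_1\equiv y_2-2$ modulo each $z\in Z$, because $z$ is shared. All other terms of \eqref{h} agree at the two times. Therefore
\[
1-\epsilon_1-\epsilon_2=-\#\{z\in Z: y_2\not\equiv0,1\pmod z\}.
\]
So $\epsilon_1$ and $\epsilon_2$ are not both zero. Suppose that both are $1$. Then $y_2$ and $y_1+1$ are walls, so $y_2\not\equiv0,1$ modulo every $z\in Z$. In case (1), the equation becomes $-1=-2$. In case (2), $y_1\equiv y_2\pmod2$, so one of the two walls would be even. Both are impossible.

Hence exactly one $\epsilon_i$ equals $1$, and $y_2\equiv0$ or $1$ modulo every $z\in Z$. Put $y=y_2$ if $\epsilon_2=1$, and $y=y_2+1$ if $\epsilon_1=1$. The wall condition gives $y\equiv1\equiv m_2$ modulo every $z\in Z$. In case (2), it also shows that $y$ is odd, as is $m_2$. So $y\equiv m_2\pmod M$, while $|y-m_2s/r|<1$. It follows that $m_2\vartheta$ has distance less than $1/M\leq\frac16$ from $\ZZ$. This contradicts the choice of $v$.
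\end{proof}

\subsection{Conclusion}

Now $\rho=\sigma$, so every integer is its own partner. Put $\lambda_a(k)=\prod_{a_j\mid k}(1-a_j)$. This function determines the multiplicity of each exponent larger than $2$. Together with $n$, it therefore determines $a$. Counting the tuples in the definition of $\kappa$ with characters gives
\[
(-1)^{\nu(m)}\kappa(m)=\frac1m\sum_{k=1}^m\lambda(\gcd(k,m)).
\]

Suppose $a\neq b$, and let $m$ be the smallest positive integer with $\lambda_a(m)\neq\lambda_b(m)$. The numbers $(-1)^{\nu}\kappa$ then differ at $m$. Since $\deg(m)\equiv\nu(m)\pmod2$, the transition is not (K). So $m$ is a wall for one tuple, say $a$, and $\kappa_b(m)=0$.

By minimality, the exponents of $b$ that divide $m$ are copies of $m$ and an even number of twos. If $m$ is even, then $a$ has no exponent $2$, so $b$ has at most one by Lemma~\ref{twos}. Also, two or more copies of $m>2$ would give $\kappa_b(m)>0$. Hence $(\nu_a,\nu_b)=(0,1)$ at $m$.

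Let $z$ be a shared exponent, and let $L$ be the least common multiple of all other exponents of $a$ and $b$. Consider the positive integers $k\equiv m\pmod L$. By \eqref{h}, the values of $h$ just before and just after $k$ do not depend on $k$. They differ by $1$, so one of them is non-zero. Assume that it is the value after $k$. In the other case, replace $k+1$ by $k-1$ and exchange ``before'' and ``after'' in the following argument.

First choose $k$ with $z\mid k+1$. At $k$, we have $(\nu_a,\nu_b)=(0,1)$, so the transition is (P). As $h\neq0$, state K fails after it. The integer $k+1$ is not a wall for either tuple, so its transition is also (P). Hence $z$ is the only exponent of either tuple that divides $k+1$.

Now choose $k$ with $z\mid k$. At $k$, we have $(\nu_a,\nu_b)=(1,2)$, so the transition is (K), and state P fails after it. By the previous paragraph, $k+1$ is a wall for both tuples. Its transition is thus neither (P) nor (X). It is not (K) either, because $h\neq0$ means that the two walls have different degrees. This contradicts Lemma~\ref{trans}.

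Hence $a=b$, and Theorem~\ref{main} is proved. \qed

\begin{rmk}
Theorem~\ref{compare} holds for all Brieskorn manifolds with $\rho\neq0$, but Section~\ref{sec5} needs the two acyclic components of a sphere. If all pairs of exponents have the same least common multiple $d$, the function $P_a$ only records $\rho d$ and one Betti number. We do not know whether the contact structure determines the exponents in that case.
\end{rmk}

\begin{thebibliography}{99}
\bibitem{APZ} N.\ Adaloglou, F.\ Pasquotto, A.\ Zanardini, \emph{Symplectic cohomology of quasihomogeneous $cA_n$ singularities}, arXiv:2404.17301.
\bibitem{BFK} M.\ Ballard, D.\ Favero, L.\ Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ.\ Math.\ IH\'ES 120, 2014.
\bibitem{BO} F.\ Bourgeois, A.\ Oancea, \emph{The Gysin exact sequence for $S^1$-equivariant symplectic homology}, J.\ Topol.\ Anal.\ 5, 2013.
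\bibitem{BGK} C.\ Boyer, K.\ Galicki, J.\ Koll\'ar, \emph{Einstein metrics on spheres}, Ann.\ of Math.\ 162, 2005.
\bibitem{BMvK} C.\ Boyer, L.\ Macarini, O.\ van Koert, \emph{Brieskorn manifolds, positive Sasakian geometry, and contact topology}, arXiv:1506.08672.
\bibitem{Br} E.\ Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent.\ Math.\ 2, 1966.
\bibitem{CDGG} B.\ Chantraine, G.\ Dimitroglou Rizell, P.\ Ghiggini, R.\ Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.
\bibitem{EL} J.\ D.\ Evans, Y.\ Lekili, \emph{Symplectic cohomology of compound Du Val singularities}, arXiv:2104.11713.
\bibitem{Fa} A.\ Fauck, \emph{Rabinowitz--Floer homology on Brieskorn spheres}, Int.\ Math.\ Res.\ Not., 2015.
\bibitem{Fr} J.\ Franel, \emph{Les suites de Farey et le probl\`eme des nombres premiers}, G\"ottinger Nachrichten, 1924.
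\bibitem{Gam} B.\ Gammage, \emph{Mirror symmetry for Berglund--H\"ubsch Milnor fibers}, arXiv:2010.15570.
\bibitem{Gan} S.\ Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.
\bibitem{GS} E.\ Gathercole, B.\ Simeonov, \emph{On the symplectic cohomology of orbifold divisor complements}, arXiv:2611.14449.
\bibitem{Gu} J.\ Gutt, \emph{The positive equivariant symplectic homology as an invariant for some contact manifolds}, J.\ Symplectic Geom.\ 15, 2017.
\bibitem{KvK} M.\ Kwon, O.\ van Koert, \emph{Brieskorn manifolds in contact topology}, Bull.\ Lond.\ Math.\ Soc.\ 48, 2016.
\bibitem{LU1} Y.\ Lekili, K.\ Ueda, \emph{Homological mirror symmetry for Milnor fibers of simple singularities}, arXiv:2004.07374.
\bibitem{LU2} Y.\ Lekili, K.\ Ueda, \emph{Rabinowitz Fukaya categories as cluster categories}, arXiv:2406.15915.
\bibitem{Mi} J.\ Milnor, \emph{Singular points of complex hypersurfaces}, Ann.\ of Math.\ Studies 61, 1968.
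\bibitem{Se1} P.\ Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom.\ Funct.\ Anal.\ 7, 1997.
\bibitem{Se2} P.\ Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom.\ Funct.\ Anal.\ 25, 2015.
\bibitem{SW} P.\ Seidel, N.\ Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J.\ Fixed Point Theory Appl.\ 24, 2022.
\bibitem{Sh} E.\ Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann.\ of Math.\ 195, 2022.
\bibitem{SZ} E.\ Shelukhin, J.\ Zhao, \emph{The $\ZZ/p\ZZ$-equivariant product-isomorphism in fixed point Floer cohomology}, arXiv:1905.03666.
\bibitem{Ue1} P.\ Uebele, \emph{Symplectic homology of some Brieskorn manifolds}, Math.\ Z.\ 283, 2016.
\bibitem{Ue2} P.\ Uebele, \emph{Periodic Reeb flows and products in symplectic homology}, J.\ Symplectic Geom.\ 17, 2019.
\bibitem{Us} I.\ Ustilovsky, \emph{Infinitely many contact structures on $S^{4m+1}$}, Int.\ Math.\ Res.\ Not., 1999.
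\bibitem{vK} O.\ van Koert, \emph{Contact homology of Brieskorn manifolds}, Forum Math.\ 20, 2008.
\bibitem{Wi} N.\ Wilkins, \emph{Quantum Steenrod squares and the equivariant pair-of-pants in symplectic cohomology}, arXiv:1810.02738.
\end{thebibliography}

\end{document}
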